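\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}\newcommand\cI{\mathcal I}\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}\newcommand\cT{\mathcal T}
\newcommand\GG{\mathbb G}\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}\newcommand\QQ{\mathbb Q}
\newcommand\Erw{\mathrm E}\newcommand\eps{\varepsilon}\newcommand\dd{\mathrm d}
\newcommand\fh{\mathfrak h}\newcommand\TC{\mathrm{TC}}
\newcommand\out{\mathrm{out}}\newcommand\rec{\mathrm{rec}}\newcommand\err{\mathrm{err}}
\newcommand\KL[2]{D_{\mathrm{KL}}(#1\|#2)}
\newcommand\bck[1]{\langle#1\rangle}

\begin{document}

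\title{The cavity method bounds the mutual information\\ on every graph of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts the mutual information in statistical inference problems on sparse random graphs. We prove that this prediction is an upper bound on \emph{every} bounded-degree graph of large girth, and that random graphs attain it. Both statements hold for any finite alphabet, any product prior and any observation channels, with no convexity or symmetry assumption. Thus, among all graphs with a given tree-like local structure, the random one is the most informative. We give three applications. No regular measurement design of large girth beats the random design. The output of any local algorithm on a Schreier graph of large girth has asymptotically at most the entropy that it has on a random Schreier graph. Finally, whenever the Potts glass has condensed on the random regular graph, it has condensed on all regular graphs of the same degree and large girth.
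\end{abstract}

\maketitle

\section{Introduction}

The cavity method of statistical physics performs a computation on an infinite tree and draws from it a conclusion about a finite graph~\cite{MM}. For Bayesian inference problems the recipe is short. One finds the distributional fixed points of Belief Propagation, evaluates the Bethe functional at each of them and keeps the best value. The result is supposed to be the mutual information between the ground truth and the observations. Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a~\cite{CKPZ} proved that the recipe is correct on Erd\H os--R\'enyi factor graphs that satisfy certain symmetry and convexity conditions, and used it to locate several information-theoretic thresholds.

The recipe sees only the tree. Its proofs, by contrast, use the randomness of the graph at every step. This leaves a basic question open. What does the cavity formula say about a graph that we are handed, or one that we design? In coding and in pooled testing the graph is ours to choose. Could a carefully built graph of large girth, perhaps an algebraic one, extract more information than a random graph does?

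The question is hard when Belief Propagation has several fixed points, as it does near a first-order transition. The best fixed point may then be out of reach of any algorithm that explores the observations locally. Moreover, long cycles in a deterministic graph may correlate the neighbors of a node in ways that no tree calculation anticipates.

We prove that the answer is nevertheless `no', for all inference problems at once. Every fixed point yields an upper bound on the mutual information on every graph of large girth, and random graphs attain the best of these bounds. Hence the cavity formula solves an extremal problem. The general results are stated in Section~\ref{Sec_general}. We begin with three applications.

\subsection{Sparse measurements}
Fix a finite set $\Omega$, a distribution $p$ on $\Omega$ with full support, and integers $d,k\geq2$. Let $P$ be a channel with $k$ inputs from $\Omega$ that is invariant under permutations of the inputs, up to relabelling the output. A \emph{design} is a bipartite graph on $n$ unknowns of degree $d$ and $dn/k$ measurements of degree $k$. The unknowns $\sigma=(\sigma_x)$ are independent samples from $p$. Each measurement applies $P$ to its neighbors, and $y$ denotes the list of outputs. Noisy group testing, quantized sparse sensing and syndrome decoding of parity check codes over finite abelian groups all have this form.

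For a channel $\alpha$ on $\Omega$ let $I(\alpha)$ be its mutual information under the input distribution $p$. Write $\alpha\otimes\beta$ for the channel that applies $\alpha$ and $\beta$ independently to the same input. Let $\hat\alpha$ be the channel that, on input $\sigma_1$, draws $\sigma_2,\ldots,\sigma_k$ from $p$ and returns the output $y_0$ of $P$ on $(\sigma_1,\ldots,\sigma_k)$ along with the outputs of $\alpha$ on $\sigma_2,\ldots,\sigma_k$. With $\alpha(\sigma_i)$ denoting such an output, the cavity prediction reads
\begin{equation}\label{eqRegular}
\cI=\min_{\alpha=\hat\alpha^{\otimes(d-1)}}\Big\{I(\hat\alpha^{\otimes d})+\frac dk\,I\big(\sigma_1,\ldots,\sigma_k;y_0\,|\,\alpha(\sigma_1),\ldots,\alpha(\sigma_k)\big)-d\big(I(\alpha\otimes\hat\alpha)-I(\alpha)\big)\Big\}.
\end{equation}

\begin{theorem}\label{Thm_design}
For every $\eps>0$ there is $g$ such that every design of girth at least $g$ satisfies $I(\sigma;y)\leq(\cI+\eps)n$. For a uniformly random design $I(\sigma;y)/n\to\cI$ in probability, as $n\to\infty$ through multiples of $k$.
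\end{theorem}

In particular, if $\cI<H(p)$, then by Fano's inequality no design of large girth permits the recovery of all but a vanishing fraction of the unknowns.

\subsection{Local algorithms}
Permutations $\alpha_1,\ldots,\alpha_r$ of $[N]$ define a right action of the free group $\mathbb F_r$ on $[N]$, and a $2r$-regular Schreier graph with edges $\{v,v\alpha_i\}$. Put independent, identically distributed labels $\xi_v$ from a finite set on the vertices. A \emph{local rule} is a function $f$ of finitely many labels, indexed by a finite set $D\subset\mathbb F_r$. Its output is $\tau=(\tau_v)_{v\in[N]}$, where $\tau_v=f((\xi_{vw})_{w\in D})$. On all Schreier graphs of large girth $\tau$ has the same local statistics. Its Shannon entropy, however, is a global quantity.

\begin{theorem}\label{Thm_local}
For every local rule there is a number $h_f$ such that $H(\tau)/N\to h_f$ in probability if the permutations are independent and uniformly random. For every $\eps>0$ there is $g$ such that $H(\tau)\leq(h_f+\eps)N$ on every Schreier graph of girth at least $g$. Consequently, on every such graph and for any vertex $v$,
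\begin{equation}\label{eqEdgeVertex}
\frac1NH(\tau)\leq\sum_{i=1}^rH(\tau_v,\tau_{v\alpha_i})-(2r-1)H(\tau_v)+\eps.
\end{equation}
\end{theorem}

Thus random sofic approximations of a free group maximize the entropy of every block factor of a Bernoulli shift. The edge--vertex inequality~\cite{Bowen,BS} says that the right-hand side of~\eqref{eqEdgeVertex} is non-negative. Theorem~\ref{Thm_local} shows that it bounds the true entropy on any graph of large girth.

\subsection{The Potts glass}
Let $q,d\geq2$ and $\beta\in\RR$. Orient the edges of a $d$-regular graph $G$ on $n$ vertices and give each edge $vw$ an independent uniformly random permutation $\kappa_{vw}$ of $[q]$. The partition function of the resulting spin glass and its mean are
\[
Z_\beta(G)=\sum_{\tau\in[q]^n}\exp\Big(-\beta\sum_{vw}\mathbf 1\{\kappa_{vw}(\tau_v)=\tau_w\}\Big),\qquad
\bar Z_n=q^n\big(1-(1-e^{-\beta})/q\big)^{dn/2}.
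\]
The model has \emph{condensed} if $\Erw\ln Z_\beta$ falls short of $\ln\bar Z_n$ by a term linear in $n$.

\begin{theorem}\label{Thm_Potts}
Let $\GG$ be the random $d$-regular graph on an even number $n$ of vertices, and suppose that $\liminf_n n^{-1}\Erw\ln(Z_\beta(\GG)/\bar Z_n)<0$. Then there are $\delta>0$ and $g$ such that $\Erw\ln Z_\beta(G)\leq\ln\bar Z_n-\delta n$ for every $d$-regular graph $G$ of girth at least $g$.
\end{theorem}

\section{The cavity method, large girth and the mutual information}\label{Sec_general}

\subsection{The mutual information}
Fix a set $\Omega$ of $q\geq2$ spins and a prior $p$ on $\Omega$ with full support. A \emph{model} $G$ is a finite bipartite graph with variable nodes $V$, constraint nodes $F$ and edges $E$, together with a channel $P_a$ for each $a\in F$. The inputs of $P_a$ are spins, one for each edge at $a$, and the output lies in a standard Borel space. The channels may differ from node to node and may be noiseless. No constraint node is isolated. We write $n=|V|$ and $\partial v$ for the neighborhood of a node $v$. Parallel edges are allowed and count as cycles of length two. In their presence subscripts such as $x\to a$ refer to a specified edge.

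The \emph{ground truth} $\sigma=(\sigma_x)_{x\in V}$ has distribution $p^{\otimes V}$. Given $\sigma$, each $a\in F$ independently produces an output $y_a$ by applying $P_a$ to $\sigma_{\partial a}$. We study
\[
\cH(G)=H(\sigma\,|\,y)=nH(p)-I(\sigma;y).
\]

\subsection{Belief Propagation}
We identify a channel on $\Omega$ with the law of the posterior that it produces from the prior $p$. This is a measure with mean $p$ on the simplex $\cP(\Omega)$. A \emph{message family} $\pi$ assigns two channels $\pi_{x\to a}$, $\pi_{a\to x}$ to each edge $xa$. Their \emph{updates} are defined as follows.
\begin{description}
\item[BP1] The update of $\pi_{x\to a}$ is $\bigotimes_{b\in\partial x\setminus a}\pi_{b\to x}$.
\item[BP2] The update of $\pi_{a\to x}$, on input $\sigma_x$, draws independent spins $\sigma_z$ from $p$ for $z\in\partial a\setminus x$. It returns the output $y_a$ of $P_a$ and the outputs of the channels $\pi_{z\to a}$ on the $\sigma_z$.
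\end{description}
A \emph{fixed point} is a family that equals its update. Using the same symbol for a channel and its output, we define the \emph{Bethe entropy}
\begin{equation}\label{eqBethe}
\cB_G(\pi)=\sum_{x\in V}H\big(\sigma_x\,|\,(\pi_{a\to x})_{a\in\partial x}\big)+\sum_{a\in F}H\big(\sigma_{\partial a}\,|\,y_a,(\pi_{x\to a})_{x\in\partial a}\big)-\sum_{xa\in E}H\big(\sigma_x\,|\,\pi_{x\to a},\pi_{a\to x}\big).
\end{equation}
In each term the spins are independent samples from $p$ and the channels act independently. Let $\cB(G)$ be the maximum of $\cB_G$ over all fixed points. It exists by compactness and Lemma~\ref{Lemma_mono} below. The following is our main result.

\begin{theorem}\label{Thm_main}
For all $p$, $\Delta$ and $\eps>0$ there is $g$ such that every model $G$ of maximum degree at most $\Delta$ and girth at least $g$ satisfies
\[
\cH(G)\geq\cB(G)-\eps n.
\]
If the girth is arbitrary and $c$ constraint nodes lie on cycles shorter than $g$, then $\cH(G)\geq\cB(G)-\eps n-2c\Delta\ln q$.
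\end{theorem}

The number $g$ depends neither on the channels nor on $n$. To see that the bound is sharp, let $\Gamma$ be a group of automorphisms of a model $G$, that is, of graph automorphisms that preserve the channels up to relabelling outputs. We call its orbits \emph{types}. Take $N$ copies of $G$ and cut every edge into a \emph{socket} at its variable node and a \emph{port} at its constraint node. Obtain $\GG_N$ by matching ports to sockets of the same type uniformly at random. For trivial $\Gamma$ this is the random $N$-lift of $G$. Let $\cB_\Gamma(G)$ be the maximum of $\cB_G$ over the fixed points that are constant on types.

\begin{theorem}\label{Thm_lift}
For every model $G$ and every $\Gamma$ we have $\cH(\GG_N)/N\to\cB_\Gamma(G)$ in probability.
\end{theorem}

Fixed points pull back to covers. Hence no cover of $G$ of large girth is asymptotically more informative than the random lift.

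The girth assumption cannot be dropped. Let $p$ be uniform on $\{0,1\}^2$, and let $G$ be a four-cycle with variable nodes $x,z$ and constraint nodes $a,b$. Both $a$ and $b$ reveal the first bit of $\sigma_x$. In addition, $a$ reveals the bit of $\sigma_z$ that this first bit selects, and $b$ reveals the other one. Then $\cH(G)=\ln2$. In a random lift half of the copies of $z$ have the same bit revealed twice, so $\cB(G)=\frac32\ln2$.

\subsection{The condensation phase transition}
Let $Q_a$ be the law of the output of $P_a$ on independent inputs from $p$, and let $\psi_a(\,\cdot\,,\tau)$ be the density of $P_a(\,\cdot\,|\tau)$ with respect to $Q_a$. Call $G$ \emph{$\eta$-soft} if $\eta\leq\psi_a\leq1/\eta$ for all $a$. The law $\PP$ of $y$ is the \emph{planted} model and $\QQ=\bigotimes_aQ_a$ is the \emph{null} model. Their likelihood ratio is the partition function
\[
Z(y)=\sum_{\tau\in\Omega^V}\prod_xp(\tau_x)\prod_a\psi_a(y_a,\tau_{\partial a}),
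\]
and $\Erw_\QQ Z=1$. Put $\cK(G)=\sum_aI(\sigma;y_a)-nH(p)+\cB(G)$.

\begin{corollary}\label{Cor_cond}
Let $G$ be $\eta$-soft of maximum degree at most $\Delta$. If its girth is at least $g(p,\Delta,\eps)$, then $\KL\PP\QQ\geq\cK(G)-\eps n$. Moreover, for some $c=c(\Delta,\eta)>0$ and any girth,
\[
\Erw_\QQ\ln Z\leq-\frac cn\KL\PP\QQ^2\qquad\mbox{and}\qquad\KL\PP\QQ\geq\frac cn(\Erw_\QQ\ln Z)^2.
\]
\end{corollary}

So among covers of large girth, the planted and null models are asymptotically closest in Kullback--Leibler divergence on the random lift.

\subsection{Discussion and related work}
The formula of~\cite{CKPZ} was extended to given degree distributions in~\cite{CHL}. Both papers obtain the upper bound on the mutual information by interpolation, under the convexity condition {\bf POS}. Without convexity, Dominguez and Mourrat~\cite{DM1,DM2} proved a one-sided bound and a critical point representation for the two-community block model, and Kireeva and Mourrat~\cite{KM} showed that a natural concavity property fails. These results concern random graphs. Theorem~\ref{Thm_main} needs neither convexity nor a random graph. We do assume that the graph is independent of the ground truth. In the teacher-student scheme of~\cite{CKPZ} this corresponds to a constant mean weight function.

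For deterministic graphs, bounds on the entropy come from the chain rule. Examples are the argument behind the area theorem bound of M\'easson, Montanari, Richardson and Urbanke~\cite{MMRU} and the percolative entropy of Austin and Podder~\cite{AP}. Such arguments follow the fixed point that a local observer can reach while information is gradually revealed. They can lose a linear term when that fixed point jumps. Theorem~\ref{Thm_main} applies to all fixed points.

In spirit our result is closer to Bethe bounds for partition functions, such as Ruozzi's theorem for log-supermodular models~\cite{Ruozzi}. Those rest on special correlation inequalities. For the permanent, the dependence on the girth was recently determined by Dong and Jain~\cite{DJ}. The entropy of processes along random sofic approximations is studied in~\cite{Bowen,Shriver2}.

Several ingredients of the proof have precedents. Lemma~\ref{Lemma_mono} extends the monotonicity of the potential function of Kumar, Young, Macris and Pfister~\cite{KYMP} from binary symmetric channels to general ones. Bounding correlations by differentiating in the amount of side information is the idea behind the pinning lemma~\cite{Montanari,CKPZ}. Lemma~\ref{Lemma_endo} is a quantitative form of endogeny in the sense of Aldous and Bandyopadhyay~\cite{AB}. The Jacobian in Section~\ref{Sec_entropy} is related to the zeta function formula of Watanabe and Fukumizu~\cite{WF}. Local resampling on tree-like graphs appears in Shriver's work on free energy~\cite{Shriver1} and in recent samplers for the non-reconstruction regime~\cite{GZ,GSZ}. Those samplers switch interactions on. We switch them off, and we resample messages rather than spins. The upper bound in Theorem~\ref{Thm_lift} uses the Aizenman--Sims--Starr scheme~\cite{ASS}, following~\cite{CKPZ,CP}.

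We do not claim equality on individual graphs, and the girth that the proof requires is enormous. The results say nothing about efficient inference.

\subsection{Preliminaries and notation}
We write $\alpha\preceq\beta$ if the output of the channel $\alpha$ can be simulated from that of $\beta$. By Blackwell's theorem~\cite{Blackwell} this is the convex order on laws of posteriors. The space of channels is weakly compact, the order is closed, and monotone sequences converge. The updates and $\cB_G$ are weakly continuous, and the updates are monotone.

Differential entropy is denoted by $\fh$. The reference measure is $Q_a$ for an output $y_a$ and Lebesgue measure otherwise. The \emph{total correlation} $\TC$ of a tuple is the Kullback--Leibler divergence of its law from the product of its marginals. Thus, in the absence of parallel edges,
\begin{equation}\label{eqTCy}
\TC(y)=\KL\PP\QQ=\sum_aI(\sigma;y_a)-I(\sigma;y).
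\end{equation}
We use the Efron--Stein, Pinsker and bounded differences inequalities, and the variational inequality $\KL\mu\nu\geq\Erw_\mu f-\ln\Erw_\nu e^f$; see~\cite{BLM}. The squared Hellinger distance $\int(\sqrt{\dd\mu}-\sqrt{\dd\nu})^2$ is subadditive over products and bounds the squared total variation distance.

Let $\cA$ be the space of functions $\Omega\to\RR$ modulo constants, identified with the Euclidean space of functions that sum to zero. For $u\in\cA$ let $\bck u\in\cP(\Omega)$ be proportional to $pe^u$. Thus $\bck u$ is the posterior that belongs to the log-likelihood vector $u$.

\section{The replica symmetric bound}

\subsection{Overview}\label{Sec_overview}
By~\eqref{eqTCy}, Theorem~\ref{Thm_main} is a lower bound on the total correlation of the outputs. We never analyze the posterior on $G$. Instead we use the ground truth to write down an approximate Belief Propagation fixed point $\tilde W$, and we estimate $\TC(y,\tilde W)$ in two ways. For a lower bound we delete the constraint nodes one by one and resample the messages near each deleted node. For an upper bound we show that $\tilde W$ has large entropy given $y$. The difference between the two estimates is the Bethe entropy.

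\subsubsection{Fields}
To make the messages smooth we add weak side information. Choose a density $\varphi$ on $\cA$, supported in the unit ball, such that $\sqrt\varphi$ is smooth and $\int\bck h\varphi(h)\dd h=p$. Such densities exist with support arbitrarily close to $0$: take a smooth bump on the simplex that is symmetric about $p$, and change variables. A \emph{field} for a spin $\omega$ is a sample $h$ from the density $\varphi(h)\bck h(\omega)/p(\omega)$. Its log-likelihood vector is $h$ itself. Let $G^+$ be the model in which each $a$ outputs, in addition to $y_a$, independent fields $h_a=(h_{xa})_{x\in\partial a}$ for the spins of its neighbors.

\subsubsection{The tree law}
Let $G$ be soft and let $\pi$ be a fixed point of $G^+$. A \emph{subtree} $S$ is a connected acyclic subgraph that contains all edges at each of its constraint nodes. The \emph{tree law} $\mu$ on $S$ is the following experiment. Draw the spins in $S$ and the outputs $(y_a,h_a)$ for $a\in S$ as in $G^+$. For each edge $xb$ with $x\in S$ and $b\notin S$, draw an independent output of $\pi_{b\to x}$ on $\sigma_x$, called a \emph{seed}. Outputs and seeds form the \emph{data}. For $x\in S$ and $a\in\partial x$ let $u_{a\to x}\in\cA$ be the log-likelihood vector for $\sigma_x$ of the data on the far side of the edge $xa$. Put
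\[
m_{x\to a}=\sum_{b\in\partial x\setminus a}u_{b\to x},\qquad W_x=(u_{a\to x})_{a\in\partial x},\qquad u_a=(u_{a\to x})_{x\in\partial a},\qquad m_a=(m_{x\to a})_{x\in\partial a}.
\]
As $\pi$ is a fixed point, $u_{a\to x}$ and $m_{x\to a}$ realize the channels $\pi_{a\to x}$ and $\pi_{x\to a}$. For the same reason the joint law of the spins, outputs and vectors $W_x$ on $S$ does not change when $S$ is enlarged. Every expression involving $u$, $m$ or $W$ refers to the tree law on a large enough subtree.

Consider a path $x_0,a_1,x_1,\ldots,a_\ell,x_\ell$ in $S$. Let $\Psi(\omega,\omega')$ be the likelihood, given $\sigma_{x_0}=\omega$ and $\sigma_{x_\ell}=\omega'$, of the data in the component of $S-\{x_0,x_\ell\}$ that contains $a_1$. Define
\[
\gamma(x_0,x_\ell)=\max_{\omega_1,\omega_2,\omega_1',\omega_2'}\ln\frac{\Psi(\omega_1,\omega_1')\Psi(\omega_2,\omega_2')}{\Psi(\omega_1,\omega_2')\Psi(\omega_2,\omega_1')},\qquad
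\chi_\ell=\sum\Erw[\gamma(x_0,x_\ell)^2],
\]
where the sum ranges over all such paths of length $2\ell$ in $G$. An arbitrary fixed point can be traded for one of bounded susceptibility $\sum_\ell\chi_\ell$.

\begin{proposition}\label{Prop_stable}
For all $p,\Delta,\eps$ there are $\eta>0$, a density $\varphi$ and $\chi<\infty$ with the following property. Let $G_0$ be a model of maximum degree at most $\Delta$ and girth at least $g$, and let $\pi_0$ be a fixed point. Then there are an $\eta$-soft model $G$, whose graph is that of $G_0$ with one unary constraint node added at each variable node, and a fixed point $\pi$ of $G^+$ such that
\[
\cH(G_0)\geq\cH(G)-\eps n,\qquad\cB_{G^+}(\pi)\geq\cB_{G_0}(\pi_0)-\eps n,\qquad\sum_{1\leq\ell\leq g/8}\chi_\ell\leq\chi n.
\]
\end{proposition}

Fix such a pair $(G,\pi)$. The letter $C$ denotes constants that depend only on $p,\Delta,\eta,\varphi,\chi$, and subscripts indicate further dependencies. We always take $g$ large in terms of all other parameters, so that every ball that we consider is a tree.

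\subsubsection{Messages on the graph}
Let $\cD_L(x)$ consist of the spins and the outputs $(y_a,h_a)$ within distance $2L$ of $x$, and let $\bar W_x=\Erw_\mu[W_x\,|\,\cD_L(x)]$. This function can be evaluated on the actual spins and outputs of $G^+$. With independent standard Gaussian vectors $\xi_x$ and $s\in(0,1)$ set
\[
\tilde W_x=\bar W_x+s\xi_x.
\]
Then $(y,\tilde W)$ is a random tuple on the whole of $G$, with one coordinate for each node. Here $y$ does not include the fields. In this section $o(n)$ denotes a term whose ratio to $n$ tends to zero, uniformly in $(G,\pi)$, if first $g\to\infty$, then $L\to\infty$ and finally $s\to0$.

For fixed $y_a,m_a$ the map $h_a\mapsto u_a$ is a diffeomorphism (Lemma~\ref{Lemma_Phi}). Let $D_a$ be its derivative, and put
\[
J_a=\sum_{x\in\partial a}\fh(u_{a\to x}\,|\,m_{x\to a})-\fh(y_a,u_a\,|\,m_a).
\]
All these entropies are finite, since the densities are bounded and have bounded support (Section~\ref{Sec_Markov}).

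\begin{proposition}\label{Prop_lower}
We have $\TC(y,\tilde W)\geq\sum_aJ_a-o(n)$.
\end{proposition}

\begin{proposition}\label{Prop_upper}
We have $\TC(y,\tilde W)\leq\TC(y)+\sum_x\fh(W_x)-\sum_a\big(\fh(h_a|\sigma)+\Erw\ln\det D_a\big)+o(n)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
A change of variables and conditional independence given the spins yield
\begin{align*}
\fh(y_a,u_a|m_a)&=\Erw\ln\det D_a+\fh(h_a|\sigma)-I(\sigma;y_a)+I(\sigma_{\partial a};y_a,h_a|m_a),\\
\fh(u_{a\to x}|m_{x\to a})&=\fh(u_{a\to x}|\sigma_x)+I(\sigma_x;u_{a\to x}|m_{x\to a}),\\
\fh(W_x)&=\textstyle\sum_{a\in\partial x}\fh(u_{a\to x}|\sigma_x)+I(\sigma_x;W_x).
\end{align*}
Insert these into Propositions~\ref{Prop_lower} and~\ref{Prop_upper}. The differential entropies and determinants cancel, and~\eqref{eqTCy} leaves
\begin{equation}\label{eqInfoForm}
I(\sigma;y)\leq\sum_xI(\sigma_x;W_x)+\sum_aI(\sigma_{\partial a};y_a,h_a|m_a)-\sum_{xa}I(\sigma_x;u_{a\to x}|m_{x\to a})+o(n).
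\end{equation}
Since $H(\sigma_{\partial a}|m_a)=\sum_{x\in\partial a}H(\sigma_x|m_{x\to a})$, the three sums add up to $nH(p)-\cB_{G^+}(\pi)$. Hence $\cH(G)\geq\cB_{G^+}(\pi)-o(n)$. Together with Proposition~\ref{Prop_stable} this proves the first assertion.

For the second, delete the $c$ constraint nodes on short cycles. This raises $\cH$ by at most $c\Delta\ln q$. The restriction of a fixed point to the remaining model dominates its update, and its Bethe entropy has dropped by at most $c\Delta\ln q$. Now apply Lemma~\ref{Lemma_mono} and the first assertion.
\end{proof}

We prove Proposition~\ref{Prop_stable} in Section~\ref{Sec_stable}. After preparations in Sections~\ref{Sec_Markov} and~\ref{Sec_nonrec}, Propositions~\ref{Prop_lower} and~\ref{Prop_upper} follow in Sections~\ref{Sec_delete} and~\ref{Sec_entropy}. Section~\ref{Sec_lift} contains the proof of Theorem~\ref{Thm_lift}.

\subsection{Stable fixed points}\label{Sec_stable}
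In any model, call $\pi$ a \emph{subsolution} if each message is $\preceq$ its update, and a \emph{supersolution} if each message is $\succeq$ its update. The family of uninformative channels is a subsolution.

\begin{lemma}\label{Lemma_mono}
Starting from a subsolution or supersolution $\pi$, alternately apply {\bf BP1} to all edges and {\bf BP2} to all edges. The iterates converge to a fixed point $\pi'$ with $\cB_G(\pi')\geq\cB_G(\pi)$.
\end{lemma}
\begin{proof}
The iterates are monotone and remain subsolutions, respectively supersolutions. So they converge to a fixed point, and it suffices to check that no step decreases $\cB_G$.

For a node $v$ with incoming channels $\alpha=(\alpha_e)$, let $H_v(\alpha)$ be its term in~\eqref{eqBethe} and let $\out_e(\alpha)$ be the update that it sends along $e$. Write $\sigma_e$ for the spin on $e$. Suppose that $\alpha_e\preceq\beta_e$ for all $e$, and generate $\alpha_e$ from $\beta_e$. Replace $\alpha$ by $\beta$ one edge at a time. The step at $e$ lowers $H_v$ by $I(\sigma_e;\beta_e|\alpha_e,\out_e(\alpha'))$, where $\alpha\preceq\alpha'\preceq\beta$ is the current family. For a further independent channel $\nu$ we have
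\[
I(\sigma_e;\beta_e|\alpha_e,\nu)=I(\sigma_e;\beta_e|\alpha_e)-I(\nu;\beta_e|\alpha_e),
\]
which decreases as $\nu$ becomes more informative. Therefore
\begin{equation}\label{eqSandwich}
\sum_eI(\sigma_e;\beta_e|\alpha_e,\out_e(\beta))\leq H_v(\alpha)-H_v(\beta)\leq\sum_eI(\sigma_e;\beta_e|\alpha_e,\out_e(\alpha)).
\end{equation}
Now change the messages into one side of the graph from $\alpha$ to $\beta$, keeping the reverse messages $\nu_e$. Then $\cB_G$ changes by $\sum_eI(\sigma_e;\beta_e|\alpha_e,\nu_e)-\sum_v(H_v(\alpha)-H_v(\beta))$. By~\eqref{eqSandwich} this is non-negative if $\nu_e\preceq\out_e(\alpha)$ for all $e$, which covers a step up from a subsolution. It is non-positive if $\nu_e\succeq\out_e(\beta)$ for all $e$, which covers a step down from a supersolution.
\end{proof}

We record three properties of $\gamma=\gamma(x_0,x_\ell)$ in a soft model with fields. Changing one spin changes the likelihood of any of the data by a bounded factor. This also holds for seeds, because $\pi_{b\to x}$ equals its update. Hence all messages are bounded by $C$, and so are $\gamma$ and the ratios of the entries of $\Psi$. Further,
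\[
u_{a_\ell\to x_\ell}(\omega')=\ln\sum_\omega\bck{m_{x_0\to a_1}}(\omega)\Psi(\omega,\omega').
\]
\begin{description}
\item[G1] As $m_{x_0\to a_1}$ ranges over $\cA$, the message $u_{a_\ell\to x_\ell}$ stays in a set of diameter at most $C\gamma$.
\item[G2] The derivative of $u_{a_\ell\to x_\ell}$ with respect to $m_{x_0\to a_1}$ has norm at most $C\gamma$.
\item[G3] The joint posterior of $(\sigma_{x_0},\sigma_{x_\ell})$ is at total variation distance at least $\gamma/C$ from the product of its marginals.
\end{description}
Indeed, {\bf G1} is immediate from the formula. The derivative in {\bf G2} is the conditional expectation operator given $\sigma_{x_\ell}$, taken modulo constants, and its rows agree up to factors $e^{\pm\gamma}$. The posterior in {\bf G3} has entries at least $1/C$ and the same cross ratios as $\Psi$, whereas a product measure has cross ratios one.

\begin{proof}[Proof of Proposition~\ref{Prop_stable}]
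Let $\eta>0$ be small. First replace each output $y_a$, with probability $\eta$ and without notice, by an independent sample from $Q_a$. The resulting model $G_1$ is $\eta$-soft, since $\psi_a\leq(\min p)^{-\Delta}$ always holds. Revealing which outputs were replaced, and their old values, shows that
\[
\cH(G_1)\leq\cH(G_0)+|F|\big(H(\eta,1-\eta)+\eta\Delta\ln q\big).
\]
Moreover, $\pi_0$ is a supersolution of $G_1$ and $\cB_{G_1}(\pi_0)\geq\cB_{G_0}(\pi_0)$. Lemma~\ref{Lemma_mono} provides a fixed point $\pi_1$ of $G_1$ with $\cB_{G_1}(\pi_1)\geq\cB_{G_0}(\pi_0)$.

A \emph{probe} of a spin equals that spin with probability $1/2$ and is uniformly random otherwise. For $\theta\in[0,\eta]$ obtain $G^\theta$ from $G_1$ by attaching to each variable node a unary constraint node that outputs a probe with probability $\theta$ and a blank otherwise. Then $G^\theta$ is $\eta$-soft and $\cH(G^\theta)\leq\cH(G_1)$. Choose $\varphi$ such that a field carries mutual information at most $\eta$. Extend $\pi_1$ to the new edges by uninformative channels. This is a subsolution of $(G^\theta)^+$ with Bethe entropy at least $\cB_{G_1}(\pi_1)-\eta(\Delta+1+\ln q)n$. Let $\pi^\theta$ be the fixed point that Lemma~\ref{Lemma_mono} produces from it. If $\eta$ is small enough, the first two inequalities of the proposition hold for $(G^\theta,\pi^\theta)$ and every $\theta$.

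The family $\pi^\theta$ increases with $\theta$. So $\Lambda(\theta)=\sum_xH(\sigma_x|(\pi^\theta_{a\to x})_{a\in\partial x})$ is non-increasing, with values in $[0,n\ln q]$. Fix $\theta\in(0,\eta)$ at which $\Lambda$ is differentiable with $-\Lambda'(\theta)\leq n\ln q/\eta$. Let $\ell=\lfloor g/8\rfloor$. Consider the tree law of $\pi^\theta$ on the ball of radius $2\ell$ around $x$, enlarged by the unary nodes of its boundary. Keep its seeds but raise the probability of a probe to $\theta'\geq\theta$, and let $\Lambda_x(\theta')$ be the conditional entropy of $\sigma_x$ given the data. As $\pi^{\theta'}\succeq\pi^\theta$, we have $\sum_x\Lambda_x(\theta')\geq\Lambda(\theta')$, with equality at $\theta'=\theta$. Differentiating the polynomials $\Lambda_x$ gives
\[
-\Lambda'(\theta)\geq\sum_x\ \sum_{z:\,\mathrm{dist}(x,z)\leq2\ell}I(\sigma_x;\mbox{a probe of }\sigma_z\,|\,\mbox{all other data})\geq\frac1C\sum_{j=1}^\ell\chi_j.
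\]
The last step uses {\bf G3}, the invertibility of the probe channel and Pinsker's inequality. Note that $\gamma(x,z)$ does not involve the probe at $z$. The constant depends only on $p,\Delta,\eta$.
\end{proof}

\subsection{The messages as a Markov field}\label{Sec_Markov}
For a constraint node $a$ and $v=(v_x)\in\cA^{\partial a}$ define
\[
\Phi_a(v)_x(\omega)=v_x(\omega)+\ln\sum_{\tau:\,\tau_x=\omega}\psi_a(y_a,\tau)\prod_{z\in\partial a\setminus x}\bck{v_z}(\tau_z).
\]
We suppress the dependence on $y_a$; all bounds are uniform in it. Bayes' rule gives the Belief Propagation equation
\begin{equation}\label{eqBP}
m_a+u_a=\Phi_a(m_a+h_a).
\end{equation}

\begin{lemma}\label{Lemma_Phi}
The map $\Phi_a$ is a diffeomorphism of $\cA^{\partial a}$. The derivatives of orders one to three of $\Phi_a$ and $\Phi_a^{-1}$ are bounded by $C$, and $1/C\leq\det\Phi_a'\leq C$. The diagonal blocks of $\Phi_a'$ are identity matrices.
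\end{lemma}
\begin{proof}
The derivatives of $\Phi_a$ are combinations of cumulants of indicator variables, so they are bounded. Let $\nu$ be the law on $\Omega^{\partial a}$ proportional to $\psi_a(y_a,\tau)\prod_x\bck{v_x}(\tau_x)$. The derivative $\Phi_a'(v)$ maps $(f_x)_x$ to $(\Erw_\nu[\sum_zf_z(\tau_z)|\tau_x])_x$. It is self-adjoint for the inner product with squared norm $\sum_x\mathrm{Var}_\nu f_x$, and its quadratic form is $\mathrm{Var}_\nu\sum_xf_x$. The density of $\nu$ with respect to $\bigotimes_x\bck{v_x}$ lies in $[\eta^2,\eta^{-2}]$. Hence $\mathrm{Var}_\nu\sum_xf_x\geq\eta^4\sum_x\mathrm{Var}_\nu f_x$, and all eigenvalues are at least $\eta^4$. This bounds the determinant from below and, by Cramer's rule, the inverse matrix from above. Hadamard's global inverse function theorem completes the proof.
\end{proof}

By~\eqref{eqBP}, given $m_a=m$ the pair $(y_a,u_a)$ has the density
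\[
K_a(y_a,u|m)=\frac{\prod_x\varphi(h_x)}{\det\Phi_a'(m+h)}\sum_\tau\psi_a(y_a,\tau)\prod_x\frac{\bck{m_x}(\tau_x)\bck{h_x}(\tau_x)}{p(\tau_x)},\qquad h=\Phi_a^{-1}(m+u)-m.
\]
It vanishes unless $|u|\leq C$. By Lemma~\ref{Lemma_Phi} and the smoothness of $\sqrt\varphi$, the function $\sqrt{K_a}$ is bounded and $C$-Lipschitz in $(u,m)$. Consequently the density $\kappa_{xa}$ of $u_{a\to x}$ is bounded and $C$-Lipschitz.

Given $\sigma_x=\omega$, the messages $u_{a\to x}$ are independent with densities $\kappa_{xa}(u)\bck u(\omega)/p(\omega)$. So $W_x$ has the density
\[
w_x=\sum_\omega p(\omega)\prod_{a\in\partial x}\frac{\kappa_{xa}(u_{a\to x})\bck{u_{a\to x}}(\omega)}{p(\omega)}.
\]
Given the other coordinates of $W_x$, the coordinate $u_{a\to x}$ has the density $\kappa_{xa}\zeta_{xa}$, where
\[
\zeta_{xa}=\sum_\omega\bck{m_{x\to a}}(\omega)\bck{u_{a\to x}}(\omega)/p(\omega).
\]
On the support of $\kappa_{xa}$ we have $1/C\leq\zeta_{xa}\leq C$. Define
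\[
r_a=\frac{K_a(y_a,u_a|m_a)}{\prod_{x\in\partial a}\kappa_{xa}(u_{a\to x})\zeta_{xa}},\qquad\mbox{so that}\qquad J_a=\Erw\ln r_a.
\]

\begin{lemma}\label{Lemma_Markov}
Under the tree law on $S$, given $W_z$ the coordinates of $(y,W)$ in different components of $S-z$ are independent. The tuple $(y,W)$ has the density $\prod_{x\in S}w_x\prod_{a\in S}r_a$. This density is $C_{|S|}$-Lipschitz in $W$ and vanishes unless $|W|\leq C_{|S|}$.
\end{lemma}
\begin{proof}
The joint density of the data in the branches at $z$, relative to the product of their marginals, is $\sum_\omega p(\omega)\prod_a\bck{u_{a\to z}}(\omega)/p(\omega)$. It depends on $W_z$ only, so the branches are independent given $W_z$. The messages in a branch are functions of $W_z$ and of the data in that branch. This proves the Markov property. By the definition of $K_a$, the function $r_a$ is the density of $(y_a,(W_x)_{x\in\partial a})$ relative to the product of the marginals. The product formula follows. In it the factors $\kappa_{xa}$ of edges in $S$ cancel. What remains is a product of functions that are bounded and Lipschitz near the support.
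\end{proof}

\subsection{Non-reconstruction}\label{Sec_nonrec}
We first show that the messages are nearly local functions of spins and outputs.

\begin{lemma}\label{Lemma_endo}
For $1\leq\ell\leq g/8$ we have $\sum_x\Erw|W_x-\Erw[W_x|\cD_\ell(x)]|^2\leq Cn/\ell$.
\end{lemma}
\begin{proof}
Use the tree law on the ball of radius $2\ell$ around $x$. Given $\cD_\ell(x)$, the seeds at different boundary nodes are independent. By {\bf G1}, redrawing the seeds at $z$ changes $W_x$ by at most $C\gamma(z,x)$. So by the Efron--Stein inequality the sum is at most $C\chi_\ell$. The sum is non-increasing in $\ell$, and $\sum_\ell\chi_\ell\leq\chi n$.
\end{proof}

The next lemma is the reason for the fields. Let $W^{(R)}=(W_z)_{\mathrm{dist}(x,z)=2R}$. Let $\rec_R(x)$ be the expected $L^1$-Wasserstein distance between the conditional law of $W_x$ given $W^{(R)}$ and its unconditional law.

\begin{lemma}\label{Lemma_rec}
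For every $\delta>0$ there is $R_0$, independent of $(G,\pi)$, such that $\sum_x\rec_R(x)\leq\delta n$ for some $R\leq R_0$.
\end{lemma}
\begin{proof}
Fix $x$, an integer $r\geq1$ and $R\geq r+3$. Let $t_x$ be the total variation distance between the law of $(\cD_r(x),W^{(R)})$ and the product of its two marginals. As $W_x$ is bounded,
\begin{equation}\label{eqRec1}
\rec_R(x)\leq2\Erw|W_x-\Erw[W_x|\cD_r(x)]|+Ct_x.
\end{equation}

Couple two copies of the tree law on the ball of radius $2R$. They share all spins and data at distance at least $2r+2$ from $x$, including the seeds, and are otherwise conditionally independent. Mark the second copy by primes. Then $\cD_r'(x)$ is independent of the first copy, and vice versa. Hence $t_x$ is at most the expected total variation distance between the conditional laws of $W^{(R)}$ and of $W'^{(R)}$ given $(\cD_r(x),\cD_r'(x))$. By convexity we may condition on more.

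Let $b$ range over the constraint nodes at distance $2R-1$. Let $z_b$ be the neighbor of $b$ closer to $x$, and let $U_b=u_{b\to z_b}$. This inward message is the same in both copies. We condition on $\cD_{R-1}(x)$, $\cD'_{R-1}(x)$ and all $U_b$. This determines the outward messages $m_{z_b\to b}$ and $m'_{z_b\to b}$. The data behind the different $b$ are now independent. As $U_b$ is a sufficient statistic, the law of the data behind $b$ depends on $U_b$ only. Let $O_b$ consist of $y_b$, $u_b$ and the seeds behind $b$, the latter given as log-likelihood vectors. Then $W^{(R)}$ is a function of $(O_b)_b$. The conditional laws of $O_b$ and $O_b'$ differ only in the value of $m_{z_b\to b}$ that is inserted into~\eqref{eqBP}.

Suppose that $\sigma_{z_b}$ is drawn from $p$ and a fixed value $m$ is inserted. Then $U_b$ has density $\kappa_{z_bb}$, whatever $m$ is, and the law of the seeds does not depend on $m$ either. Given the seeds, $(y_b,u_b)$ has the density $K_b/\zeta_{z_bb}$, because drawing $\sigma_{z_b}$ from $\bck m$ instead would tilt this law by $\zeta_{z_bb}$. The square root of this density has bounded support and is $C$-Lipschitz in $m$. So if $\mathsf H_b^2(U;m,m')$ denotes the squared Hellinger distance of the two laws of $O_b$ given $U_b=U$, then
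\[
\int\mathsf H_b^2(U;m,m')\kappa_{z_bb}(U)\,\dd U\leq C|m-m'|^2.
\]
In our coupling $m_{z_b\to b}$ and $m'_{z_b\to b}$ do not depend on $U_b$. Given the rest of the conditioning, $U_b$ has density at most $C\kappa_{z_bb}$. Subadditivity of the squared Hellinger distance therefore gives
\[
t_x^2\leq C\sum_b\Erw|m_{z_b\to b}-m'_{z_b\to b}|^2.
\]
Let $v_b$ be the variable node at distance $2r+2$ on the path from $x$ to $z_b$. The two copies influence $m_{z_b\to b}$ differently only through the message that enters $v_b$ from the direction of $x$. So $|m_{z_b\to b}-m'_{z_b\to b}|\leq C\gamma(v_b,z_b)$ by {\bf G1}. Summing over $x$ yields $\sum_xt_x^2\leq C_r\chi_{R-r-2}$. With~\eqref{eqRec1} and Lemma~\ref{Lemma_endo} we obtain
\[
\sum_x\rec_R(x)\leq Cn/\sqrt r+C_r\sqrt{n\chi_{R-r-2}}.
\]
Choose $r$ large. Among the first $j$ admissible values of $R$ there is one with $\chi_{R-r-2}\leq\chi n/j$, and we choose $j$ large.
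\end{proof}

\subsection{The lower bound}\label{Sec_delete}
In this section we prove Proposition~\ref{Prop_lower}. Let $P_0$ be the law of $(y,\tilde W)$. We may assume that $\TC(P_0)<\infty$. For a law $P$ on such tuples and a subtree $S$, write $\|P-\mu\|_S$ for the total variation distance between the marginal of $P$ on $S$ and the law of $(y,W)$ under the tree law.

\subsubsection{Test functions}
Let $\delta>0$ and
\[
f_a=\ln\frac{K_a+\delta}{\prod_{x\in\partial a}(\kappa_{xa}+\delta)\zeta_{xa}}.
\]
We use this formula when every message lies in a fixed ball that contains all possible messages. We extend it by first projecting each message onto that ball. Then $f_a$ is a function of $(y_a,(W_x)_{x\in\partial a})$ that is bounded by $C_\delta$ and $C_\delta$-Lipschitz in the $W_x$. Jensen's inequality gives $\Erw\ln(1+\delta/\kappa_{xa}(u_{a\to x}))\leq C\delta$. Under the product $\mu_a^\otimes$ of the marginals of $y_a$ and of the $W_x$, the vector $u_a$ has conditional density $\prod_x\kappa_{xa}\zeta_{xa}$ given the other coordinates. Hence
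\begin{equation}\label{eqTest}
\Erw_\mu f_a\geq J_a-C\delta,\qquad\Erw_{\mu_a^\otimes}e^{f_a}\leq1+C\delta.
\end{equation}
Use Lemma~\ref{Lemma_rec} to choose $R$, bounded in terms of $\delta$, such that $C_\delta\sum_x\rec_R(x)\leq\delta n$ for the constant $C_\delta$ in~\eqref{eqGain2} below.

\subsubsection{Deleting one constraint node}
Let $G'$ be obtained from $G$ by deleting some constraint nodes. Let $P'$ be a law with one coordinate for each node of $G'$. Deleting a node does not change the space in which $W_x$ lives. For a constraint node $a$ of $G'$ and $x\in\partial a$, let $T_x$ be the ball of radius $2R$ around $x$ in $G'-a$. Let $S_x$ be its set of nodes at distance exactly $2R$, and let $Z_x$ be the coordinates in $T_x\setminus S_x$. The balls $T_x$ are disjoint.

Obtain $P''$ from $P'$ as follows. Discard $y_a$. Then redraw each $Z_x$ independently from its conditional law under $P'$ given $W_{S_x}$. All remaining one-node marginals are preserved. The density of $P''$ relative to their product is a function of the coordinates that were kept, times functions of the pairs $(Z_x,W_{S_x})$. Each of these factors has the same law under $P'$ and $P''$. Therefore
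\begin{equation}\label{eqGain}
\TC(P')=\TC(P'')+\KL{P'}{Q_a\otimes P''}\geq\TC(P'')+\Erw_{P'}f_a-\ln\Erw_{Q_a\otimes P''}e^{f_a}.
\end{equation}

Let $S=\{a\}\cup\bigcup_xT_x$. We use the following elementary fact: redrawing a block from the conditional law of $P'$ instead of that of $\mu$ costs at most $2\|P'-\mu\|_S$ in total variation. If we start from $\mu$ and redraw according to $\mu$, then given $(W_{S_x})_x$ the new $W_x$ are independent. Since $S_x$ is part of the sphere of radius $2R$ in $G$, convexity shows that the conditional law of $W_x$ is at expected Wasserstein distance at most $\rec_R(x)$ from its marginal. So~\eqref{eqTest} and~\eqref{eqGain} give
\begin{equation}\label{eqGain2}
\TC(P')-\TC(P'')\geq J_a-C\delta-C_\delta\Big(\|P'-\mu\|_S+\sum_{x\in\partial a}\rec_R(x)\Big).
\end{equation}

\subsubsection{Deleting all constraint nodes}
Color the constraint nodes with $k\leq C_R$ colors such that nodes of the same color are at distance more than $4R+2$. Delete them one color class after the other. Within a class the operations affect disjoint subtrees. Let $G_c$ and $P_c$ be the graph and the law after $c$ classes. Let $\err_c(x,r)$ be the maximum of $\|P_c-\mu\|_S$ over the subtrees $S$ of $G_c$ within distance $r$ of $x$ in $G$. We claim that
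\begin{equation}\label{eqErr}
\err_c(x,r)\leq C_{r,R}\,\err_{c-1}(x,r+4R).
\end{equation}
Indeed, enlarge $S$ by all balls $T_z$ of class $c$ that meet it. The result $S'$ is a subtree of $G_c$ within distance $r+4R$ of $x$. The marginal of $P_c$ on $S'$ arises from that of $P_{c-1}$ by redrawing at most $C_{r,R}$ blocks $Z_z$. As $T_z$ is a full ball of $G_c$, the set $S_z$ separates $T_z\setminus S_z$ from the rest of $S'$. By Lemma~\ref{Lemma_Markov}, redrawing $Z_z$ according to $\mu$ preserves the tree law on $S'$ exactly, and so does not increase the distance to it. The elementary fact above now implies~\eqref{eqErr}.

It remains to bound $\err_0$. On a subtree $S$, the laws of $(y,\bar W+s\xi)$ and $(y,W+s\xi)$ are at distance at most $s^{-1}\sum_{z\in S}\Erw|W_z-\bar W_z|$. By Lemma~\ref{Lemma_Markov}, the laws of $(y,W+s\xi)$ and $(y,W)$ are at distance at most $C_{|S|}s$. So Lemma~\ref{Lemma_endo} gives
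\[
\sum_x\err_0(x,r)\leq C_r\big(s+1/(s\sqrt L)\big)n=o(n)
\]
for every fixed $r$. Apply this with $r=2R+2+4Rk$. By~\eqref{eqErr}, the terms $\|P'-\mu\|_S$ in~\eqref{eqGain2} add up to $o(n)$ over all deletions. The final total correlation is non-negative. Summing~\eqref{eqGain2} thus yields $\TC(P_0)\geq\sum_aJ_a-C\delta n-o(n)$. As $\delta$ was arbitrary, Proposition~\ref{Prop_lower} follows.\qed

\subsection{The upper bound}\label{Sec_entropy}
In this section we prove Proposition~\ref{Prop_upper}. Let $\delta>0$, and let $\hat w_x=(w_x+\delta e_x)/(1+\delta)$, where $e_x$ is the density proportional to $\exp(-|W_x|)$. Then $\ln\hat w_x$ is $C/\delta$-Lipschitz. By Lemma~\ref{Lemma_endo},
\begin{equation}\label{eqUp1}
\TC(y,\tilde W)\leq\TC(y)-\fh(\tilde W|y)-\sum_x\Erw\ln\hat w_x(\tilde W_x)\leq\TC(y)-\fh(\tilde W|y)+\sum_x\fh(W_x)+\delta n+o(n).
\end{equation}
Regard $\bar W$ and $\tilde W$ as vectors $\bar u$ and $\tilde u=\bar u+s\xi$ in $\cA^E$, a space of dimension $M=(q-1)|E|$ with $n\leq M\leq Cn$. Since $\bar u$ is a function of $(\sigma,y,h)$, evaluating $I(\tilde u;h|y,\sigma)$ in two ways gives
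\begin{equation}\label{eqUp2}
\fh(\tilde W|y)\geq\fh(\tilde u|y,\sigma)=\sum_a\fh(h_a|\sigma)+\frac M2\ln(2\pi es^2)-\fh(h|\tilde u,y,\sigma).
\end{equation}
Thus we need to show that the messages determine the fields accurately.

For $u\in\cA^E$ let $(Au)_{xa}=\sum_{b\in\partial x\setminus a}u_{xb}$. Solving~\eqref{eqBP} for the fields defines the map
\[
\Xi(u)_a=\Phi_a^{-1}((Au+u)_a)-(Au)_a.
\]
Let $D(u)$ be the block diagonal matrix with blocks $\Phi_a'(\Phi_a^{-1}((Au+u)_a))$. Then
\[
\Xi'(u)=D(u)^{-1}(I-B(u)),\qquad\mbox{where }B(u)=(D(u)-I)A.
\]
The operator norms of $D$ and $B$ are at most $C$. By Lemma~\ref{Lemma_Phi}, the block of $B$ at $(xa,zb)$ vanishes unless $z\in\partial a\setminus x$ and $b\in\partial z\setminus a$. So $B$ is a weighted non-backtracking matrix. For any fixed $J$ and large girth, the powers $B,\ldots,B^J$ have trace zero and pairwise disjoint supports, and each of their blocks comes from a single path.

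Each block of $\Xi$, $D$ and $B^j$ is a Lipschitz function of boundedly many nearby coordinates. So we may compare $\bar u$ with the exact messages under the tree law, block by block. For the exact messages $\Xi$ returns $h$, the blocks of $D$ are the $D_a$, and by the chain rule a block of $B^j$ is a derivative as in {\bf G2}. Hence Lemma~\ref{Lemma_endo} and the bound on $\sum_j\chi_j$ give
\begin{equation}\label{eqUp3}
\Erw|\Xi(\bar u)-h|^2\leq\frac{Cn}L,\qquad\sum_{j=1}^J\Erw\|B(\bar u)^j\|_{\mathrm{HS}}^2\leq Cn+\frac{C_Jn}L,\qquad\Erw\ln\det D(\tilde u)=\sum_a\Erw\ln\det D_a+o(n),
\end{equation}
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm.

Next we invert $I-B$ approximately by a matrix of determinant one. For an integer $t\geq1$ consider the Weierstrass factor
\[
(1-z)\exp\Big(\sum_{j=1}^tz^j/j\Big)=1-\sum_{j>t}c_jz^j.
\]
Its derivative is $-z^t\exp(\sum_{j\leq t}z^j/j)$. The coefficients of this exponential lie between zero and those of $1/(1-z)$. Hence $0\leq c_j\leq1/j$. As the function is entire, we can choose $J=J(t)$ such that $\sum_{j>J}c_j\|B\|^j\leq1/t$ for all our matrices $B$. Let
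\[
\Theta=\exp\Big(\sum_{j=1}^tB(\tilde u)^j/j\Big)D(\tilde u).
\]
This matrix is a function of $(\tilde u,y)$ with $\|\Theta\|\leq C_t$. Since the traces vanish, $\det\Theta=\det D(\tilde u)$. Moreover, $\Theta\,\Xi'(\tilde u)=I-\sum_{j>t}c_jB(\tilde u)^j$.

Write $\|X\|_2=(\Erw|X|^2)^{1/2}$. Taylor's formula, applied block by block, and~\eqref{eqUp3} show that
\[
\|\Xi(\tilde u)-h-s\,\Xi'(\tilde u)\xi\|_2\leq C(s^2+L^{-1/2})\sqrt M.
\]
The terms with $j>J$ contribute at most $\sqrt M/t$ to $\|\sum_jc_jB(\tilde u)^j\xi\|_2$. In the terms with $j\leq J$ we may replace $\tilde u$ by $\bar u$ at a cost of $C_ts\sqrt M$. As $\xi$ is independent of $B(\bar u)$ and the supports are disjoint,
\[
\Big\|\sum_{t<j\leq J}c_jB(\bar u)^j\xi\Big\|_2^2=\sum_{t<j\leq J}c_j^2\,\Erw\|B(\bar u)^j\|^2_{\mathrm{HS}}\leq\frac{CM}{t^2}+\frac{C_tM}L.
\]
Altogether,
\[
\|\Theta(\Xi(\tilde u)-h)\|_2\leq s\sqrt M(1+\vartheta),\qquad\vartheta=\frac Ct+C_t\Big(s+\frac1{s\sqrt L}\Big).
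\]
Given $(\tilde u,y)$, the map $h\mapsto\Theta(\Xi(\tilde u)-h)$ is affine and invertible. Among all laws on $\RR^M$ with a given second moment the Gaussian has the largest entropy. Therefore
\[
\fh(h|\tilde u,y,\sigma)\leq\frac M2\ln(2\pi es^2)+M\vartheta-\Erw\ln\det D(\tilde u).
\]
Combine this with~\eqref{eqUp1}--\eqref{eqUp3}. As $t$ and $\delta$ were arbitrary, Proposition~\ref{Prop_upper} follows. This completes the proof of Theorem~\ref{Thm_main}.\qed

\subsection{Proof of Theorem~\ref{Thm_lift}}\label{Sec_lift}
Now $G$ is a fixed, arbitrary model. A fixed point that is constant on types induces a fixed point of $\GG_N$ with $N$ times the Bethe entropy. The expected number of cycles of any given length in $\GG_N$ is bounded. So Theorem~\ref{Thm_main} gives $\cH(\GG_N)\geq N\cB_\Gamma(G)-o(N)$ with high probability. It remains to prove that
\begin{equation}\label{eqASS}
\limsup_{N\to\infty}\Erw\cH(\GG_N)/N\leq\cB_\Gamma(G).
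\end{equation}

\subsubsection{Partial wirings}
Let $T$ be a large integer. A \emph{partial wiring} has prescribed numbers of nodes of each type, and its ports are matched injectively and uniformly at random to sockets of the same type. Unmatched sockets are \emph{free}. In addition, we draw $\theta$ uniformly from $\{0,\ldots,T-1\}$ and repeat the following $\theta$ times: choose an edge type uniformly, choose a free socket of this type uniformly, and attach to it a unary constraint node that reveals the spin.

Let $\GG_{N,T}$ be the partial wiring with $N$ copies of each variable node and $N-T^2$ copies of each constraint node. Adding, deleting or moving one constraint node changes $\cH$ by $O(1)$. Hence $\Erw\cH(\GG_{N,T})=\Erw\cH(\GG_N)+O(T^2)$. We write $o_T(1)$ for terms that vanish if first $N\to\infty$ and then $T\to\infty$.

Let $k_a$ be the degree of $a$, and let $\tilde\GG$ be the partial wiring with $N$ copies of each variable node and $N-T^2-k_a+1$ copies of each $a$. We obtain $\GG_{N,T}$ from $\tilde\GG$ by attaching $k_a-1$ further copies of each $a$ to random free sockets. Next, add to $\tilde\GG$ one new copy of each variable node, attach a new constraint node to each of its sockets, and send the other ports of these nodes to random free sockets. Up to isomorphism the result is $\GG_{N+1,T}$ conditioned on the following event: the sockets of the last copies of the variable nodes are all matched, and to distinct constraint nodes other than the $\theta$ revealing ones. This event has probability $1-O(1/N)$ for fixed $T$. Moreover, conditioning a random wiring on the partners of boundedly many sockets changes $\Erw\cH$ by $O(1)$, since the conditioned and unconditioned wirings can be coupled by boundedly many switchings. So conditioning on the event changes $\Erw\cH$ by $O(1/N)$.

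\begin{lemma}\label{Lemma_pin}
Choose a fixed number $j$ of distinct random free sockets of $\tilde\GG$, of prescribed types. The joint posterior of their spins is at expected total variation distance $o_T(1)$ from the product of its marginals.
\end{lemma}
\begin{proof}
Continue the sequence of random sockets in the definition of a partial wiring beyond step $\theta$. Let $H_i$ be the conditional entropy of the $(i+1)$st spin given the graph, the outputs of its original constraint nodes, the sockets and the first $i$ spins. By exchangeability, the expected total correlation of the posterior of the next $j$ spins is
\[
\frac1T\sum_{\theta=0}^{T-1}\sum_{i=0}^{j-1}(H_\theta-H_{\theta+i})\leq\frac{j^2\ln q}T.
\]
Prescribing the types costs a factor independent of $T$. Now apply Pinsker's inequality.
\end{proof}

\subsubsection{The increment}
For each edge type $c$ let $\rho_c$ be the empirical distribution of the posterior marginals at the free sockets of type $c$ in $\tilde\GG$. For any family $\rho$ of laws on $\cP(\Omega)$, \emph{feeding} a port of type $c$ means drawing $\nu$ from $\rho_c$, revealing it, and drawing the input from $\nu$. Let $\iota_a(\rho)$ be the mutual information between the inputs and the output of $a$ when all its ports are fed. Next, draw $\sigma_x$ from $p$ and feed all other ports of the constraint nodes at $x$. Let $\iota_x(\rho)$ be the mutual information between all these spins and all these outputs. Both quantities are conditional on the revealed $\nu$'s. For an edge $e=xa$ let $\cT(\rho)_e$ be the law of the posterior of $\sigma_x$ in the second experiment with $a$ left out. All three depend continuously on $\rho$.

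When new constraint nodes are attached, $\cH$ drops by the conditional mutual information between their inputs and outputs. This is a uniformly continuous function of the joint posterior of the inputs. There are at least $T^2-T$ free sockets of each type, so sampling with and without replacement differ by $o_T(1)$. Lemma~\ref{Lemma_pin} therefore gives
\begin{equation}\label{eqIncr}
\Erw\cH(\GG_{N+1,T})-\Erw\cH(\GG_{N,T})=\Erw\tilde\cB(\rho)+o_T(1),\qquad\tilde\cB(\rho)=\sum_x\big(H(p)-\iota_x(\rho)\big)+\sum_a(k_a-1)\iota_a(\rho).
\end{equation}

\begin{lemma}\label{Lemma_fix}
For every edge $e$ of type $c$ and every continuous $f:\cP(\Omega)\to[0,1]$ we have $\Erw|\int f\dd\rho_c-\int f\dd\cT(\rho)_e|=o_T(1)$.
\end{lemma}
\begin{proof}
Let $e=xa$ and fix an integer $\ell$. Add $\ell$ new copies of $x$ to $\tilde\GG$ as above, but leave their sockets $e$ free and mark them. Call the result $\GG'$. Up to isomorphism and total variation distance $O(1/N)$, this is a partial wiring in which $\ell$ uniformly random free sockets of type $c$ have been marked. Indeed, in the latter experiment the marked sockets lie with probability $1-O(1/N)$ on distinct variable nodes whose other sockets are matched to distinct constraint nodes that are not revealing ones. Deleting these nodes then leaves a copy of $\tilde\GG$.

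Let $X$ be the average of $f$ over the posterior marginals in $\GG'$ at the marked sockets. By the sampling description, $X$ is within $O(\ell^{-1/2})+o_T(1)$ in $L^1$ of the average over all free sockets of type $c$ in $\GG'$. All but $O(\ell)$ of these were free in $\tilde\GG$. By Lemma~\ref{Lemma_pin}, the spin at a random one of them is nearly independent of the spins at the sockets that were used. So its marginal changes by $o_T(1)$ in expectation, and the average equals $\int f\dd\rho_c+o_T(1)$.

On the other hand, Lemma~\ref{Lemma_pin} shows that, given $\rho$, the marked marginals can be coupled with $\ell$ independent samples from $\cT(\rho)_e$ at expected distance $o_T(1)$. So $X$ is also within $O(\ell^{-1/2})+o_T(1)$ of $\int f\dd\cT(\rho)_e$. Finally, let $\ell\to\infty$.
\end{proof}

By Lemma~\ref{Lemma_fix} and compactness, every limit law of $\rho$ as $N\to\infty$ and then $T\to\infty$ is supported on families with $\rho_c=\cT(\rho)_e$ for all $e\in c$. In such a family each $\rho_c$ has mean $p$. Letting $\pi_{x\to a}=\rho_c$ for $xa\in c$ and defining $\pi_{a\to x}$ by {\bf BP2}, we obtain a fixed point that is constant on types. The chain rule gives
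\[
\iota_x(\rho)=I\big(\sigma_x;(\pi_{a\to x})_{a\in\partial x}\big)+\sum_{a\in\partial x}\big(\iota_a(\rho)-I(\sigma_x;\pi_{a\to x}|\pi_{x\to a})\big).
\]
Rewriting~\eqref{eqBethe} as we did after~\eqref{eqInfoForm}, we find $\tilde\cB(\rho)=\cB_G(\pi)\leq\cB_\Gamma(G)$. Thus the increments in~\eqref{eqIncr} are at most $\cB_\Gamma(G)+o_T(1)$. Summing over $N$ and letting $T\to\infty$ proves~\eqref{eqASS}.\qed

\section{Applications}

\subsection{Proof of Theorem~\ref{Thm_design}}
Let $G$ be the complete bipartite graph with $k$ variable nodes and $d$ constraint nodes, all with channel $P$. Let $\Gamma$ consist of all permutations of the two sides. There is a single edge type, and $\GG_N$ is the configuration model for designs with $n=kN$. The fixed points that are constant on types are the solutions of $\alpha=\hat\alpha^{\otimes(d-1)}$. Rewriting~\eqref{eqBethe} as before gives $\cB_\Gamma(G)=k(H(p)-\cI)$.

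Each such $\alpha$ defines a fixed point on every design, with the same Bethe entropy per variable node. So the first assertion follows from Theorem~\ref{Thm_main}. The second follows from Theorem~\ref{Thm_lift}, because the configuration model is simple with probability bounded away from zero, and is then uniform.\qed

\subsection{Proof of Theorem~\ref{Thm_local}}
We turn the local rule into an inference problem by Kilian's randomization of branching programs~\cite{Kilian}. Barrington's theorem~\cite{Barrington} implies that every Boolean function of finitely many bits is an ordered product of elements of $S_5$, each depending on a single bit, with value the identity for output $0$ and a fixed five-cycle for output $1$. Apply this to each bit of $f$. We obtain a finite group $\mathsf K$, an injection $\iota$ of the range of $f$ into $\mathsf K$, words $w_1,\ldots,w_J\in\mathbb F_r$ and maps $g_j$ from labels to $\mathsf K$ such that
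\[
\iota(\tau_v)=g_1(\xi_{vw_1})\cdots g_J(\xi_{vw_J}).
\]
By inserting factors equal to the identity we may assume that $J\geq2$, and that $w_{j+1}$ is $w_j$ times a generator or its inverse.

Let the \emph{keys} $\mathsf k_{v,j}$, $1\leq j<J$, be independent and uniform in $\mathsf K$. Let $\mathsf k_{v,0}=\mathsf k_{v,J}=1$, and put
\[
y_{v,j}=\mathsf k_{v,j-1}^{-1}\,g_j(\xi_{vw_j})\,\mathsf k_{v,j}.
\]
Given the labels, the tuples $(y_{v,j})_j$ are independent and uniform subject to having product $\iota(\tau_v)$. Hence $H(y)=H(\tau)+N(J-1)\ln|\mathsf K|$.

Store $\mathsf k_{v,j}$ on the edge from $vw_j$ to $vw_{j+1}$. All edges that belong to the same generator store the same number of keys. After padding with unused keys, every edge carries a uniform spin from one finite set $\Omega$. Make the edges variable nodes and the vertices constraint nodes. The vertex $z$ draws $\xi_z$ as private channel noise and outputs $(y_{zw_j^{-1},j})_j$. This uses only the spins on its $2r$ edges, and the channel is the same for all $z$.

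The resulting model $G_\alpha$ is an $N$-lift of a model $G$ with one constraint node, joined by double edges to $r$ variable nodes. Random permutations yield the random lift. Further, $H(y)=H(\sigma)-\cH(G_\alpha)+H(y|\sigma)$. The first and last terms are fixed multiples of $N$, up to $O(1)$ for each loop of the Schreier graph. Thus $H(\tau)=c_fN-\cH(G_\alpha)$ up to such errors, for a constant $c_f$. Theorems~\ref{Thm_main} and~\ref{Thm_lift} give the first two assertions with $h_f=c_f-\cB(G)$.

Finally, let $F$ be the right-hand side of~\eqref{eqEdgeVertex} without $\eps$. By the weak law of large numbers, the empirical vertex and edge distributions of $\tau$ are close to their values on the tree. For random permutations, the expected number of labellings whose empirical distributions are within $\delta$ of these values is at most $\exp(N(F+\delta')+o(N))$, where $\delta'\to0$ as $\delta\to0$. This is Bowen's first moment computation~\cite{Bowen}. By Markov's inequality $h_f\leq F$.\qed

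\subsection{Proof of Corollary~\ref{Cor_cond} and Theorem~\ref{Thm_Potts}}
The first assertion of the corollary follows from Theorem~\ref{Thm_main} and~\eqref{eqTCy}. Changing one output changes $\ln Z$ by at most $2\ln(1/\eta)$. Under $\QQ$ the outputs are independent. Under $\PP$ they are functions of $O(n)$ independent variables, each of which affects at most $\Delta$ outputs. So under both laws $\ln Z$ is sub-Gaussian with variance proxy $O(n)$. Apply the variational inequality to multiples of $\ln Z$. It shows that both $\KL\PP\QQ=\Erw_\PP\ln Z$ and $\KL\QQ\PP=-\Erw_\QQ\ln Z$ are at least
\[
\frac cn(\Erw_\PP\ln Z-\Erw_\QQ\ln Z)^2=\frac cn\big(\KL\PP\QQ+\KL\QQ\PP\big)^2.
\]
This proves the corollary.

For Theorem~\ref{Thm_Potts} let $p$ be uniform on $[q]$ and $k=2$. Let $P$ output, on input $(\omega,\omega')$, a permutation $\kappa$ with probability proportional to $\exp(-\beta\mathbf 1\{\kappa(\omega)=\omega'\})$. This channel is soft, and it is symmetric up to the relabelling $\kappa\mapsto\kappa^{-1}$. The null model has uniform permutations, and $Z=Z_\beta/\bar Z_n$.

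By the hypothesis, the last inequality of the corollary and Jensen's inequality, the mean of $\KL\PP\QQ/n$ on the random regular graph is bounded away from zero along a subsequence. By~\eqref{eqTCy} and Theorem~\ref{Thm_design} it converges, say to $2\delta_0>0$. The same theorem gives $\KL\PP\QQ\geq\delta_0n$ on every $d$-regular graph of large enough girth. Hence $\Erw_\QQ\ln Z\leq-c\delta_0^2n$ on all of these graphs.\qed

\end{document}
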